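\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{ithm}{Theorem}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rb}{\overline\rho}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

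\title{A computation of intrinsic multiplicities over ramified fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be odd and let $K$ be an arbitrary finite extension of $\Q_p$. We express the intrinsic (Breuil--M\'ezard) multiplicity of a non-Steinberg Serre weight in a two-dimensional mod $p$ representation of $G_K$ as a characteristic number of a Kisin scheme. For irreducible representations, we deduce the list of all weights of multiplicity one, for every $K$, and a closed formula for all multiplicities when the ramification index is at most $2$. In particular, Kisin's prediction that these multiplicities are $0$ or $1$ holds for $\Q_p$ and $\Q_{p^2}$ and for no other field.

In higher ramification we compute a family of multiplicities exactly. They depend on the number of vanishing sums of roots of unity modulo $p$.
\end{abstract}

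\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Modularity lifting theorems rest on the geometry of local deformation rings, and the Breuil--M\'ezard conjecture \cite{BM} describes the special fibres of these rings in terms of representation theory. Let $p$ be odd, let $K/\Q_p$ have ramification index $e$ and residue degree $f$, and let $\rb:G_K\to\GL_2(\overline\F_p)$ be continuous. Gee and Kisin \cite{GK} proved the conjecture for the potentially Barsotti--Tate deformation rings of $\rb$. Their theorem attaches to each Serre weight $\sigma$ an integer $m_{\rb}(\sigma)\geq0$, its \emph{intrinsic multiplicity}. These integers determine the Hilbert--Samuel multiplicities of all the special fibres.

For $K$ unramified and $\rb$ irreducible, Kisin conjectured that $m_{\rb}(\sigma)\leq1$ \cite[Conj.~2.3.2]{Ki2}. Caruso, David and M\'ezard \cite[Th.~1]{CDM1} proved this for $K=\Q_{p^2}$ and $p\geq5$, apart from two families of pairs $(\rb,\sigma)$. They also observed that the deformation rings they computed are governed by a Kisin variety. For reducible representations of $G_{\Q_p}$, Sander \cite{Sa} found the values $2$ and $4$. More recently, Le Hung, M\'ezard and Morra \cite{LMM} gave presentations of the tame deformation rings for $K$ unramified and $p>16f+7$. Caraiani, Emerton, Gee and Savitt \cite{CEGS1,CEGS2} showed, for all $K$, that $m_{\rb}(\sigma)$ is the multiplicity at $\rb$ of a component of a moduli stack when $\sigma$ is not Steinberg. Kansal and Savoie \cite{KS} determined the singular components for $K$ unramified and $p>3$. For ramified $K$ there are local models in small weight \cite{Ba}, but we know of no general computation of the multiplicities.

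This article treats all fields $K$. In \S\ref{ss:res} we attach to $(\rb,\sigma)$ an explicit projective scheme $\cG$ of chains of lattices in the $\varphi$-module of $\rb$, with a tautological line bundle $\cL$. Write $c_{\mathrm F}(\cG)$ for its Fulton class, which is the total Chern class of the tangent bundle when $\cG$ is smooth.

\begin{ithm}[\emph{cf.} Theorem \ref{t:main} and Corollary \ref{c:one}]\label{A}
For every $K$, every $\rb$ and every non-Steinberg weight $\sigma$,
\[
m_{\rb}(\sigma)=\int_{\cG}\exp\big(2c_1(\cL)\big)\cap c_{\mathrm F}(\cG).
\]
This number is $1$ if and only if $\cG$ is a reduced point.
\end{ithm}

Suppose now that $\rb$ is irreducible. A twist of the Steinberg weight then has the same multiplicity as the corresponding character, so nothing is lost by excluding it. We call \emph{presentation} of $\sigma$ a way of obtaining $\sigma$ from $\rb$ by Schein's recipe \cite{Sc}. It involves integers $0\leq\delta_j\leq e-1$. One explicit family of presentations, which we call \emph{pinched}, is exceptional (Definition \ref{d:pres}).

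\begin{ithm}[\emph{cf.} Theorem \ref{t:unique} and Corollary \ref{c:fields}]\label{B}
Let $K$ be arbitrary, $\rb$ irreducible and $\sigma$ non-Steinberg.
\begin{itemize}
\item If $\sigma$ has no presentation, then $m_{\rb}(\sigma)=0$.
\item If it has exactly one, put $\kappa=\sum_{j=0}^{f-1}\min(\delta_j,e-1-\delta_j)$. Then $m_{\rb}(\sigma)=2^\kappa+1$ if the presentation is pinched, and $m_{\rb}(\sigma)=2^\kappa$ otherwise.
\item If it has several, then $m_{\rb}(\sigma)\geq2$.
\end{itemize}
All multiplicities of all irreducible $\rb$ are at most $1$ if and only if $K$ is $\Q_p$ or $\Q_{p^2}$.
\end{ithm}

The first item is known \cite{GK,GLS}. The last sentence includes the two families left open in \cite{CDM1}. For weights with several presentations we prove the following two results.

\begin{ithm}[\emph{cf.} Theorem \ref{t:e2}]\label{C}
Let $e\leq2$, let $f$ be arbitrary and let $\rb$ be irreducible. Then $m_{\rb}(\sigma)$ is given by the sum \eqref{e:closed} over independent sets of a graph. The graph is read off from $\sigma$ and from the base $p$ digits of $\rb|_{I_K}$.
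\end{ithm}

\begin{ithm}[\emph{cf.} Theorem \ref{t:sums}]\label{D}
Let $k\geq2$ and let $K$ be totally ramified with $3k+1\leq e\leq p-1$. Let $\sigma$ be the standard representation of $\GL_2(\F_p)$, and let $\rb$ be irreducible with tame inertia weights $k$ and $e+1-k$. Then
\[
m_{\rb}(\sigma)=3\cdot2^{k-1}-\frac{2^k-z_k(p)}{k},
\]
where $z_k(p)$ is the number of subsets of $\mu_k(\overline\F_p)$, the empty one included, whose sum is zero.
\end{ithm}

For $e\geq3$ we do not reduce the integral of Theorem \ref{A} to a closed form in every case. Theorem \ref{D} shows that such a form cannot be purely combinatorial. For $k=16$ and $e=49$, the weight, the digits and the presentations are the same for all $p>49$. Yet the multiplicity is $94224$ for all large $p$ and is strictly larger for $p=97$.

The article is organised as follows. Section \ref{s:mot} recalls the results we use and counts presentations. Section \ref{s:tools} constructs a resolution of the component attached to $\sigma$. It follows Kisin's method \cite{Ki1} and the splitting models of Pappas and Rapoport \cite{PR1}; related constructions appear in \cite{GLS,Ba,BLL}. Section \ref{s:method} proves Theorem \ref{A} and gives equations for the Kisin scheme when $e<p$. Section \ref{s:work} applies the method to prove Theorems \ref{B}, \ref{C} and \ref{D}.

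\section{Motivations: the intrinsic multiplicities}\label{s:mot}

\subsection{Multiplicities and components}

\subsubsection{Notation}
Throughout, $p>2$, $q=p^f$, $\F=\overline\F_p$ and $\cO=\F[[u]]$. Number the embeddings $\tau_j:\F_q\to\F$ by $j\in\Z/f\Z$, with $\tau_{j+1}^p=\tau_j$. Let $\omega_j$ be the associated fundamental characters of $I_K$. Let $\omega'_j$, $j\in\Z/2f\Z$, be those of level $2f$, with $(\omega'_{j+1})^p=\omega'_j$ and $\omega'_j\omega'_{j+f}=\omega_j$. Every Serre weight is a twist of
\[
\sigma_r=\bigotimes_j(\Sym^{r_j-1}\F^2)^{\tau_j},\qquad 1\leq r_j\leq p.
\]
It is \emph{Steinberg} if all $r_j$ equal $p$. We write $\mult$ for Hilbert--Samuel multiplicities. The multiplicity of a stack at a point is that of any smooth chart.

An \'etale $\varphi$-module over an $\F$-algebra $R$ is a family $(D_j)_{j\in\Z/f\Z}$ of finite projective $R((u))$-modules with maps $\varphi:D_j\to D_{j+1}$. These maps are $R$-linear and semilinear for $u\mapsto u^p$, and their linearisations are bijective. Let $\cR$ be the stack of those of rank $2$. For a lattice $\Lambda\subset D_j$, let $\Phi\Lambda\subset D_{j+1}$ be the lattice spanned by $\varphi(\Lambda)$.

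Let $K_\infty$ be obtained from $K$ by adjoining a compatible system of $p$-power roots of a uniformiser. Let $D(\rb)$ be the module attached to $\rb|_{G_{K_\infty}}$ by Fontaine's contravariant functor. We number components so that the rank one module $\varphi(x_j)=u^{a_j}x_{j+1}$ has inertial character $\prod\omega_j^{a_j}$.

\subsubsection{The components}
For an inertial type $\tau$, let $R^\tau_{\rb}$ be the framed potentially Barsotti--Tate deformation ring. Let $\overline\sigma(\tau)$ be the reduction of the associated representation of $\GL_2(\cO_K)$. We normalise as in \cite{CDM1}: on inertia, the lifts have determinant $\det\tau$ times the cyclotomic character. By \cite[Th.~A]{GK} there are unique integers $m_{\rb}(\sigma)\geq0$ such that
\[
\mult(R^\tau_{\rb}/\varpi)=\sum_\sigma[\overline\sigma(\tau):\sigma]\,m_{\rb}(\sigma)\qquad\text{for all }\tau,
\]
where $\varpi$ is a uniformiser of the coefficient ring. They are unchanged when $\rb$ and $\sigma$ are twisted simultaneously.

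The next statement collects \cite[Th.~1.1]{CEGS1} and \cite[Th.~1.1--1.4, \S\S3 and 7]{CEGS2}. We have translated it into our normalisation by a cyclotomic twist and Cartier duality.

\begin{thm}[Caraiani--Emerton--Gee--Savitt]\label{t:cegs}
To each non-Steinberg weight $\sigma$ is attached a reduced irreducible closed substack $\cZ(\sigma)\subset\cR$. It is algebraic, of finite type and of dimension $ef$, and the following hold.
\begin{enumerate}
\item For $\tau$ tame, the union of the $\cZ(\sigma)$ over the constituents $\sigma$ of $\overline\sigma(\tau)$ is the image of the stack of rank $2$ mod $p$ Breuil--Kisin modules $\mathfrak M$ of height $\leq1$, with descent data of type $\tau$, which satisfy the determinant condition. On $\F$-points, this closed condition says that each isotypic part of $\mathfrak M_{j+1}/\Phi\mathfrak M_j$ has dimension $e$.
\item A dense set of $\F$-points of $\cZ(\sigma_r\otimes\xi\circ\det)$ consists of non-split extensions. Their Galois representations have a subcharacter equal to $\xi\prod\omega_j^{r_j+e-1}$ and a quotient equal to $\xi$ on inertia.
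\item $m_{\rb}(\sigma)$ is the multiplicity of $\cZ(\sigma)$ at $D(\rb)$ if $\rb$ has a tamely potentially Barsotti--Tate lift. Every $\rb$ has one, except the twists of tr\`es ramifi\'e extensions of the trivial character by the cyclotomic character.
\item If $\rb$ is irreducible, then $m_{\rb}(\sigma_{(p,\dots,p)})=m_{\rb}(\sigma_{(1,\dots,1)})$.
\end{enumerate}
\end{thm}

Assertion (3) is the numerical form of their geometric Breuil--M\'ezard theorem. Indeed, $R^\tau_{\rb}/\varpi$ is generically reduced, and its reduced quotient is a versal ring of the union in (1). Moreover, $\sigma$ is a linear combination of the $\overline\sigma(\tau)$ with $\tau$ tame.

For the tr\`es ramifi\'e representations excluded in (3), all non-Steinberg multiplicities vanish. We define their Kisin schemes to be empty and do not consider them again. \emph{From now on, $\sigma=\sigma_r$ is not Steinberg.}

\subsection{Presentations of a weight}

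Let $\rb$ be irreducible. Fix $\chi$ with $\rb|_{I_K}=\chi\oplus\chi^q$, so that $\chi\neq\chi^q$.

\begin{defn}\label{d:pres}
A \emph{presentation} of $\sigma$ is a family $(\eta_j,\delta_j)_{j\in\Z/2f\Z}$ of non-negative integers such that
\[
\eta_j+\eta_{j+f}=1,\qquad \delta_j+\delta_{j+f}=e-1,\qquad
\chi=\prod_{j\in\Z/2f\Z}(\omega'_j)^{a_j},\quad\text{where } a_j=\eta_jr_j+\delta_j.
\]
It is \emph{critical} if, after a translation of the indices,
\[
\eta_0=\dots=\eta_{f-1}=0,\qquad (r_j,\delta_j)=(p-e,0)\ \ (0\leq j\leq f-2),\qquad \delta_{2f-1}=p-r_{f-1}\geq1.
\]
It is \emph{pinched} if, in addition, $\delta_{f-1}<\delta_{2f-1}$.
\end{defn}

A presentation can exist only if
\begin{equation}\label{e:det}
\chi^{q+1}=\prod_j\omega_j^{r_j+e-1}.
\end{equation}
The character $\psi=\omega'_{f-1}/\omega'_{2f-1}$ has order $q+1$, and $\omega'_j/\omega'_{j+f}=\psi^{p^{f-1-j}}$ for $0\leq j<f$. So, under \eqref{e:det}, there is an integer $h$ such that the presentations are the solutions $(\eta_j,\delta_j)_{0\leq j<f}$ of
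\begin{equation}\label{e:cong}
\sum_{j=0}^{f-1}(\eta_jr_j+\delta_j)p^{f-1-j}\equiv h\pmod{q+1}.
\end{equation}
The condition $\chi\neq\chi^q$ reads
\begin{equation}\label{e:irr}
\sum_{j=0}^{f-1}(a_j-a_{j+f})p^{f-1-j}\not\equiv0\pmod{q+1}.
\end{equation}

\begin{lem}\label{l:count}
Assume \eqref{e:det} and $e\geq p$. Then $\sigma$ has a presentation. If it has only one, then $e=p$ and $f=1$, and up to translation $(\eta_0,\delta_0)=(0,r_0-1)$. This presentation is critical.
\end{lem}

\begin{proof}
Fix $\eta$ and let $\delta$ vary. The left side of \eqref{e:cong} takes every value if $e>p$, and every value but one if $e=p$. In the second case, changing a single $\eta_j$ changes the missing value. So there are at least $2^f$ presentations if $e>p$, and at least $2^{f-1}$ if $e=p$.

For $e=p$ and $f=1$ the missing values are $-1$ and $r_0-1$. They leave the solutions $(1,p-r_0)$ and $(0,r_0-1)$ respectively, and these are translates of each other.
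\end{proof}

\section{Tools from the theory of $\varphi$-modules}\label{s:tools}

\subsection{Lattices and Schubert varieties}

\begin{lem}\label{l:rank1}
If $N_j\subset R((u))$ are lattices with $\Phi N_j=N_{j+1}$ for all $j\in\Z/f\Z$, then $N_j=R[[u]]$.
\end{lem}

\begin{proof}
The least exponent $v_j$ of $u$ occurring in $N_j$ satisfies $v_{j+1}=pv_j$, so it is zero. The same holds for the inverse lattices.
\end{proof}

Let $\widetilde S_n$ be the scheme of matrices $G\in\mathrm M_2(\cO)$ with $\det G\in u^n\cO^\times$. Taking the span of the rows makes it a $\GL_2(\cO)$-torsor over a Schubert variety $S_n$. Local statements about $\widetilde S_n$ are understood after truncation modulo a large power of $u$. We recall the proof of the following standard facts.

\begin{lem}\label{l:schubert}
The scheme $\widetilde S_n$ is a normal local complete intersection. It is smooth where $G(0)\neq0$, and the complement of this locus has codimension at least $2$. Put $k=\min(\delta,n-\delta)$. The tangent cone at $G_0=\mathrm{diag}(u^\delta,u^{n-\delta})$ is the scheme of matrices $\Xi$ with
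\[
u^\delta\Xi_{22}+u^{n-\delta}\Xi_{11}\equiv0\pmod{u^n},\qquad \det\Xi\equiv0\pmod{u^k},
\]
and the multiplicity at $G_0$ is $2^k$.
\end{lem}

\begin{proof}
The equations are the first $n$ coefficients of $\det(G_0+\Xi)$. Their initial forms are the $n-k$ independent linear forms and the $k$ quadrics displayed. On the subspace $\Xi_{11}=\Xi_{22}=0$, the quadrics become $\Xi_{12}\Xi_{21}\equiv0\pmod{u^k}$, which has codimension $k$. So the initial forms are a regular sequence. This gives the tangent cone and the multiplicity.

Every point is a two-sided translate of some $G_0$. The locus $G(0)=0$ is $u\widetilde S_{n-2}$, which has codimension $n+2$ among all matrices. Normality follows from Serre's criterion.
\end{proof}

\subsection{A resolution of the components}\label{ss:res}

For lattices, write $\Lambda'\subset_1\Lambda$ if $\Lambda/\Lambda'$ is an invertible $R$-module killed by $u$.

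\begin{defn}
Let $\cY^\flat$ be the stack of rank $2$ \'etale $\varphi$-modules $D$ with lattices $L'_j\subset_1L_j\subset D_j$ such that
\[
M_j:=\Phi L_j+u^{-r_j}\Phi L'_j\quad\text{satisfies}\quad M_j\subset L_{j+1}\ \text{ and }\ \det M_j=u^{e-1}\det L_{j+1}.
\]
Let $\cY$ be the stack of such data together with chains
\[
M_j=\Lambda_{j,0}\subset_1\Lambda_{j,1}\subset_1\dots\subset_1\Lambda_{j,e-1}=L_{j+1}.
\]
The \emph{Kisin schemes} $\cG$ and $\cG^\flat$ are the scheme-theoretic fibres of $\cY$ and $\cY^\flat$ over $D(\rb)$. The $ef$ line bundles $L'_j/uL_j$ and $\Lambda_{j,i}/\Lambda_{j,i-1}$ are called \emph{tautological}, and $\cL$ is their tensor product.
\end{defn}

If $L_j=\langle x,y\rangle$ and $L'_j=\langle x,uy\rangle$, then $M_j$ has the basis $u^{-r_j}\varphi(x)$, $\varphi(y)$, because $r_j\leq p$. The lattices $L_j$ have bounded height, so $\cY$ and $\cY^\flat$ are representable and projective over $\cR$ \cite[\S2]{PR2}. They coincide when $e\leq2$.

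For $\Lambda'\subset_1\Lambda$, put $T(\Lambda',\Lambda)=\Hom(\Lambda'/u\Lambda,\Lambda/\Lambda')$. The next formula is analogous to the Kodaira--Spencer filtration on splitting models of Hilbert modular varieties \cite{RX}.

\begin{prop}\label{p:chart}
The stack $\cY$ is smooth and irreducible of dimension $ef$. In $K$-theory its tangent complex is
\begin{equation}\label{e:tangent}
\sum_j\Big(T(L'_j,L_j)+\sum_{i=1}^{e-1}T(\Lambda_{j,i-1},\Lambda_{j,i})^\vee\Big).
\end{equation}
The stack $\cY^\flat$ is smooth-locally isomorphic to $(\widetilde S_{e-1})^f$, through the matrices $G_j$ of the inclusions $M_j\subset L_{j+1}$. The morphism $\cY\to\cY^\flat$ is birational.
\end{prop}

\begin{proof}
Choosing bases as above presents $\cY^\flat$ as the quotient of $(\widetilde S_{e-1})^f$ by $H^f$, where $H$ is an Iwahori group acting by $\varphi$-conjugation. Let $H_N=1+u^N\mathrm M_2(\cO)$. For $N$ large, $\varphi$ followed by conjugation by the Frobenius matrix is a contraction of $H_N$. Hence $H_N^f$ acts freely, with the same orbits as for left multiplication (\emph{cf.} \cite[\S2]{PR2}). Thus $\cY^\flat$ is the quotient of $(H_N\backslash\widetilde S_{e-1})^f$ by $(H/H_N)^f$.

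For $\cY$, the $j$-th factor is replaced by a bundle over the variety of chains ending in $L_{j+1}=\cO^2$. That variety is a tower of $e-1$ projective lines, with tangent class $\sum_iT(\Lambda_{j,i-1},\Lambda_{j,i})$. The fibre is $H_N\backslash\mathrm{Isom}(\cO^2,\Lambda_{j,0})$. It is smooth and connected, with tangent space $\End(\Lambda_{j,0})/u^N\End(L_{j+1})$. So $\cY$ is smooth and irreducible, and its tangent class is
\[
\sum_j\Big(\sum_iT(\Lambda_{j,i-1},\Lambda_{j,i})+\End(\Lambda_{j,0})-\End(L_{j+1})\cap\End(L'_{j+1})\Big).
\]
Here all lattices of endomorphisms are taken modulo $u^N\End(L_{j+1})$.

For $\Lambda'\subset_1\Lambda$, the quotients of $\End(\Lambda)$ and $\End(\Lambda')$ by their intersection are $T(\Lambda',\Lambda)$ and $T(\Lambda',\Lambda)^\vee$ respectively. Telescoping along the chain gives \eqref{e:tangent}, which has rank $ef$.

Finally, the chain is unique where $G_j(0)\neq0$, and this locus is dense by Lemma \ref{l:schubert}.
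\end{proof}

\begin{prop}\label{p:birat}
The stacks $\cY$ and $\cY^\flat$ map birationally onto $\cZ(\sigma)$.
\end{prop}

\begin{proof}
As $\cY^\flat$ is reduced, it suffices to treat $\cY$.

\emph{A tame type.} Put $\gamma_j=\sum_{i\geq0}(r_{j+i}-1)p^{-i-1}$. Then $\gamma_j\in[0,1)\cap\frac1{q-1}\Z$, and $p\gamma_j=r_j-1+\gamma_{j+1}<r_j$. Adjoin $u^{1/(q-1)}$ and set $\mathfrak M_j=L_j+u^{-\gamma_j}L'_j$, with its natural descent data. Then
\[
\Phi\mathfrak M_j\subset M_j\subset L_{j+1}\subset\mathfrak M_{j+1},
\]
and the composite has determinant $u^e$ up to a unit. So $\mathfrak M$ has height $\leq1$. The lattices $\Phi\mathfrak M_j$ and $\mathfrak M_{j+1}$ have the same type. Hence the $q-1$ isotypic parts of their quotient have the same dimension, which must be $e$. Since $\cY$ is reduced and irreducible, Theorem \ref{t:cegs}(1) shows that it maps into some $\cZ(\sigma')$.

\emph{The ordinary locus.} Let $U\subset\cY$ be the open substack where all the maps $\varphi:L_j/L'_j\to L_{j+1}/L'_{j+1}$ are invertible. It contains the point with Frobenius matrices $\mathrm{diag}(u^{r_j+e-1},1)$, so it is dense.

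Consider a point of $U$ over a local Artinian ring $R$. On $L_j/uL_j$ the map $\varphi^f$ has rank one and a unit eigenvalue. Iterating it produces a unique $\varphi$-stable \'etale direct summand $\langle y_j\rangle\subset L_j$ of rank one. Let $N\subset D$ be the submodule it spans. We claim that $(D,N)$ determines the point.

The quotient $L_{j+1}/M_j$ is cyclic, so the chains are determined by the $(L_j,L'_j)$. By Lemma \ref{l:rank1}, both $L_j\cap N_j$ and the image of $L_j$ in $D_j/N_j$ are determined. So two points with the same $(D,N)$ have bases $(x_j,y_j)$ and $(x_j+h_jy_j,y_j)$, the first vector lying in $L'_j$ in each case. The inclusions $\varphi(L'_j)\subset u^{r_j}L_{j+1}$ give
\[
\alpha_ju^{-r_j}\varphi(h_j)-\beta_ju^{e-1}h_{j+1}\in R[[u]]
\]
for some units $\alpha_j,\beta_j$. Choose $j$ for which the order $v$ of $h_j$ is least. If $v\leq0$, the first term has order $pv-r_j<v$, and its pole cannot cancel. So all $h_j$ lie in $uR[[u]]$, which proves the claim.

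\emph{Conclusion.} Let $U'\subset U$ be the dense open substack where $N\not\simeq D/N$. There $D$ has at most two submodules of rank one, so $U'\to\cZ(\sigma')$ is quasi-finite. Both stacks have dimension $ef$. Hence $\cY\to\cZ(\sigma')$ is surjective, while the image of $\cY\smallsetminus U'$ is a proper closed subset.

Take a point $D$ outside this subset which is as in Theorem \ref{t:cegs}(2). Then $N$ is its only submodule of rank one. The characters of $N$ and $D/N$ are $1$ and $\prod\omega_j^{r_j+e-1}$ on inertia, so $\sigma'=\sigma$. Since $\Hom_\varphi(N,D/N)=0$, the submodule $N$ has no non-trivial first order deformation. By the claim, the fibre over $D$ is a reduced point. The morphism is therefore a closed immersion near $D$, hence an isomorphism there.
\end{proof}

\section{A method for computing the multiplicities}\label{s:method}

\subsection{The general formula}

For a closed subscheme $X$ of a smooth variety $W$, the \emph{Fulton class} is $c_{\mathrm F}(X)=c(T_W)\cap s(X,W)$, where $s$ denotes the Segre class. It depends only on the scheme $X$ \cite[Ex.~4.2.6]{Fu}.

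Suppose that $D(\rb)$ lies on $\cZ(\sigma)$. Choose a smooth chart $V\to\cZ(\sigma)$ of pure dimension and a point $v\in V(\F)$ above $D(\rb)$. Let $W$ and $W^\flat$ be the pull-backs of $\cY$ and $\cY^\flat$ to $V$. Their fibres over $v$ are $\cG$ and $\cG^\flat$. The multiplicity of $V$ at $v$ is the degree of $s(v,V)$, and Segre classes are birationally invariant \cite[Prop.~4.2 and \S4.3]{Fu}. So Theorem \ref{t:cegs}(3) and Proposition \ref{p:birat} give
\begin{equation}\label{e:segre}
m_{\rb}(\sigma)=\int s(\cG,W)=\int s(\cG^\flat,W^\flat).
\end{equation}
If $D(\rb)$ does not lie on $\cZ(\sigma)$, then $\cG$ is empty and $m_{\rb}(\sigma)=0$.

\begin{thm}\label{t:main}
We have $m_{\rb}(\sigma)=\int_{\cG}\exp(2c_1(\cL))\cap c_{\mathrm F}(\cG)$.
\end{thm}

\begin{proof}
The scheme $W$ is smooth, so $s(\cG,W)=c(T_W)^{-1}\cap c_{\mathrm F}(\cG)$. The relative tangent bundle of $W\to\cY$ comes from $V$, so it is trivial on $\cG$. It remains to compute the Chern class of \eqref{e:tangent} on $\cG_{\mathrm{red}}$, where all lattices lie in the constant module $D(\rb)$.

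Let $\Lambda$ be one of these lattices. A rank one lattice over a reduced base is locally constant, so $\det(\Lambda/u\Lambda)$ is trivial. Hence \eqref{e:tangent} equals $\sum\mathcal N^{-2}$, the sum being over the tautological line bundles $\mathcal N$.

If $\Lambda^0\subset u\Lambda$ is a constant lattice, multiplication by $u$ gives
\[
[\Lambda/u\Lambda]=[\Lambda/u\Lambda^0]-[\Lambda/\Lambda^0]=[\Lambda^0/u\Lambda^0].
\]
So $c(\Lambda/u\Lambda)=1$. Each $\mathcal N$ is a subbundle or a quotient of some $\Lambda/u\Lambda$, and it follows that $c_1(\mathcal N)^2=0$. Therefore
\[
c(T_W)^{-1}=\prod_{\mathcal N}\big(1-2c_1(\mathcal N)\big)^{-1}=\prod_{\mathcal N}\exp\big(2c_1(\mathcal N)\big)=\exp\big(2c_1(\cL)\big).\qedhere
\]
\end{proof}

Consider a complete curve mapping to $\cG$. For a lattice $\Lambda$ over it, put $\lambda(\Lambda)=-\deg(\Lambda/\Lambda^0)$, with $\Lambda^0$ constant. This number is non-negative, because $\Lambda/\Lambda^0$ is a subbundle of a trivial bundle.

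\begin{lem}\label{l:degree}
On such a curve, $\deg\cL=\sum_j\big((p-r_j)\lambda(L_j)+(r_j-1)\lambda(L'_j)\big)\geq0$.
\end{lem}

\begin{proof}
We have $\deg(L'_j/uL_j)=\lambda(L_j)-\lambda(L'_j)$ and $\lambda(\Phi L_j)=p\lambda(L_j)$. The bundle $M_j/\Phi L_j$ is a successive extension of $r_j$ copies of $L'_j/uL_j$. Hence $\lambda(M_j)=(p-r_j)\lambda(L_j)+r_j\lambda(L'_j)$. The $j$-th chain contributes $\lambda(M_j)-\lambda(L_{j+1})$ to $\deg\cL$. Summing over $j$ gives the formula.
\end{proof}

\begin{cor}\label{c:one}
We have $m_{\rb}(\sigma)=1$ if and only if $\cG$ is a reduced point.
\end{cor}

\begin{proof}
Sufficiency follows from Theorem \ref{t:main}. Conversely, suppose that the multiplicity is $1$. As $V$ is reduced and equidimensional, it is regular at $v$ \cite[Th.~40.6]{Na}, and we may assume it smooth.

The Jacobian divisor $J$ of $W\to V$ is effective and exceptional. By the proof of Theorem \ref{t:main}, its class on each closed fibre is $2c_1(\cL)$. That proof and Lemma \ref{l:degree} apply to any \'etale $\varphi$-module, so $J$ is nef over $V$. An effective exceptional divisor which is relatively nef is zero, by the negativity lemma (\cite[Lemma~3.39]{KM}, valid in any characteristic). So $W\to V$ is \'etale, proper and birational, hence an isomorphism.
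\end{proof}

\subsection{Equations for the Kisin scheme}\label{ss:eq}

From now on $\rb$ is irreducible. Write $\chi=\prod_{i\in\Z/2f\Z}(\omega'_i)^{c_i}$ with digits $0\leq c_i\leq p-1$. After an unramified twist, which does not change the Kisin schemes, $D(\rb)$ is given by
\[
D_j=\F((u))x_j\oplus\F((u))x_{j+f},\qquad\varphi(x_i)=u^{c_i}x_{i+1}\quad(i\in\Z/2f\Z).
\]
Let $\cC_j=\langle x_j,x_{j+f}\rangle$.

Call a point of $\cG^\flat$ \emph{diagonal} if each $L_j$ has a basis $u^{l_j}x_j$, $u^{l_{j+f}}x_{j+f}$, one of whose vectors lies in $L'_j$. Put $\eta_i=1$ if that vector is $u^{l_i}x_i$, and $\eta_i=0$ otherwise. Put $a_i=c_i+pl_i-l_{i+1}$. The conditions on $M_j$ say that the integers $\delta_i=a_i-\eta_ir_i$ are non-negative and that $\delta_i+\delta_{i+f}=e-1$. Conversely, a family $(a_i)$ which represents $\chi$ comes from a unique family $(l_i)$. So \emph{diagonal points correspond bijectively to presentations}.

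\subsubsection{Bounding the lattices}
Put $\theta_i=\sum_{n\geq0}c_{i+n}p^{-n-1}\in(0,1)$, so that $p\theta_i=c_i+\theta_{i+1}$. Give $u^nx_i$ the valuation $n+\theta_i$. For a vector or a lattice, let $v$ be the least valuation of a monomial occurring in it. Then $\varphi$ multiplies $v$ by $p$.

Consider an $R$-point of $\cG^\flat$, and put $w_j=\min(v(L_j),v(L'_j)-r_j/p)$. Then $pw_j=v(M_j)\geq w_{j+1}$ for all $j$, so $w_j\geq0$. This means
\begin{equation}\label{e:bound}
L_j\subset\cC_j,\qquad L'_j\subset u\cC_j+\langle x_i\ :\ i\in\{j,j+f\},\ c_i\geq r_j\rangle.
\end{equation}
By Lemma \ref{l:rank1}, $\det L_j=u^{n_j}\det\cC_j$, where the integers $n_j\geq0$ satisfy
\begin{equation}\label{e:n}
pn_j-n_{j+1}=r_j+e-1-c_j-c_{j+f}.
\end{equation}
In particular, \eqref{e:det} holds if $\cG^\flat$ is not empty.

\subsubsection{The equations}
For $i\in\Z/2f\Z$, define
\[
(o_i,b_i,s_i)=\begin{cases}(0,\ c_i-r_i,\ r_i)&\text{if }\max(c_i,c_{i+f})\geq r_i,\\(1,\ c_i,\ p-r_i)&\text{otherwise.}\end{cases}
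\]
Let $[X_j:X_{j+f}]$ be coordinates on the $j$-th factor of $(\PP^1)^f$. We write $[\,\cdot\,]$ for the truth value of a condition. The equations below have the same shape as those found in \cite{CDM2} for Kisin varieties of tame types over unramified fields.

\begin{prop}\label{p:eq}
Suppose $e\leq p-1$. Then $\cG^\flat$ is empty unless
\begin{equation}\label{e:num}
b_j+b_{j+f}+s_j=e-1+o_{j+1}\qquad\text{for all }j.
\end{equation}
If \eqref{e:num} holds, $\cG^\flat$ is the closed subscheme of $(\PP^1)^f$ defined by
\begin{align*}
X_i&=0&&\text{if }b_i<0,\\
X_{i+1+f}&=0&&\text{if }o_{i+1}=1\text{ and }b_i+s_i=0,\\
[b_j=0]\,X_jX_{j+1+f}&=[b_{j+f}=0]\,X_{j+f}X_{j+1}&&\text{if }o_{j+1}=1.
\end{align*}
The diagonal points are the coordinate points.
\end{prop}

\begin{proof}
Put $\Delta_j=n_j+\theta_j+\theta_{j+f}$. By \eqref{e:n}, $p\Delta_j=r_j+e-1+\Delta_{j+1}$. As $\sigma$ is not Steinberg, $\Delta_j<\frac{p+e-1}{p-1}\leq2$ for all $j$. It follows that $\Delta_j<1+r_j/p$.

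If $o_j=0$, one of $\theta_j,\theta_{j+f}$ is at least $r_j/p$. Then $n_j=0$, and $L_j=\cC_j$ by \eqref{e:bound}. If $o_j=1$, then $L'_j\subset u\cC_j$, so $n_j\geq1$. Hence $n_j=1$ and $L'_j=u\cC_j$. Thus $n_j=o_j$ in both cases, and \eqref{e:n} becomes \eqref{e:num}.

The remaining lattice of the pair $(L_j,L'_j)$ has the form $u\cC_j+\langle X_jx_j+X_{j+f}x_{j+f}\rangle$. In both cases, $M_j$ is spanned by
\[
X_ju^{b_j}x_{j+1}+X_{j+f}u^{b_{j+f}}x_{j+1+f}\qquad\text{and}\qquad u^{b_i+s_i}x_{i+1}\quad(i=j,\,j+f).
\]
It has the required determinant by \eqref{e:num}. The first family of equations says that $M_j\subset\cC_{j+1}$. When $o_{j+1}=1$, the other two say that the image of $M_j$ modulo $u\cC_{j+1}$ lies in the line $L_{j+1}/u\cC_{j+1}$.
\end{proof}

\begin{rem}
The same argument applies to $K=\Q_p$, $r_0=p-1$ and $\rb$ unramified. There $\cG$ is the scheme of eigenlines of Frobenius in $\PP^1$, and $\cL=\cO_{\PP^1}(1)$. Theorem \ref{t:main} gives $2$ if $\rb$ is not scalar and $2+2=4$ if it is, in agreement with \cite{Sa}.
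\end{rem}

\subsubsection{The graph}\label{sss:graph}
Assume $e\leq p-1$ and \eqref{e:num}. We simplify the equations in two steps.

First, whenever $X_jX_{j+1+f}=X_{j+f}X_{j+1}$ is one of the equations, identify $[X_j:X_{j+f}]$ with $[X_{j+1}:X_{j+1+f}]$. This cannot happen for all $j$, since $\chi\neq\chi^q$.

Second, as long as some equation reads $X_i=0$, delete that factor and substitute $X_i=0$, $X_{i+f}=1$ in the other equations. If this produces $1=0$, then $\cG^\flat$ is empty.

Otherwise $\cG^\flat$ is cut out by quadratic monomials in a product of $m\geq0$ projective \emph{lines}. Each line $\ell$ comes from a set of identified indices $j\in\Z/f\Z$, and we put
\[
d_\ell=\sum_{j\in\ell}(s_j+o_j-1).
\]
Let $\Gamma$ be the graph whose vertices are the $2m$ coordinates, with an arrow $X_i\to X_{i+1+f}$ for each remaining monomial $X_iX_{i+1+f}$. At most one arrow leaves each line, and at most one enters it. So the components of $\Gamma$ are oriented paths, possibly single vertices, and at most one oriented cycle.

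A cycle passes once through each line, and it can occur only if no factor was deleted. Going round it adds $f+mf$ to the index, so its length $m$ is odd. For $m=1$ it is a loop, that is, an equation $X^2=0$.

\section{The method at work}\label{s:work}

\subsection{Weights with a single presentation}

In this subsection $K$ is arbitrary.

\begin{lem}\label{l:point}
Suppose that $\sigma$ has exactly one presentation. If it is not critical, $\cG^\flat$ is a reduced point. If it is critical, with indices as in Definition \ref{d:pres}, then $\cG^\flat=\operatorname{Spec}\F[t]/(t^2)$, and the universal lattices are
\begin{equation}\label{e:family}
L_j=\langle x_j+tx_{j+f},\,ux_{j+f}\rangle,\qquad L'_j=u\cC_j\qquad(0\leq j<f).
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $e\leq p-1$. By \S\ref{sss:graph}, $\cG^\flat$ is a torus-stable closed subscheme of $(\PP^1)^m$ with a single fixed point. So it is supported at that point. It is reduced unless $\Gamma$ has a loop, since otherwise its equations are squarefree monomials.

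A loop occurs exactly when there are $f-1$ identifications, one monomial and no linear equation. After translation, this means that all $o_j$ equal $1$, that $c_{f-1}$ is the only non-zero digit, and that $s_{f-1}\geq1$. By \eqref{e:num}, we then have $p-r_j=e$ for $0\leq j\leq f-2$, and $p-r_{f-1}=e-c_{f-1}$. The lattices are given by \eqref{e:family}, and the presentation is critical with $\delta_{f-1}=c_{f-1}-1$. Conversely, a critical presentation has these digits, and so gives a loop.

If $e\geq p$, Lemma \ref{l:count} leaves only the critical case $e=p$, $f=1$, $(c_0,c_1)=(r,0)$, where $r=r_0<p$. By \eqref{e:bound} and \eqref{e:n}, $L=u\cC+\langle X_0x_0+X_1x_1\rangle$. The inclusion $\Phi L\subset L$ gives $X_1^2=0$, so we may write $[X_0:X_1]=[1:t]$. Let $\alpha(x_0+tx_1)+\beta ux_1$ span $L'/uL$. The remaining condition is
\[
\alpha x_1+\alpha tu^{-r}x_0+\beta u^{p-r}x_0\in L.
\]
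It is equivalent to $\alpha=0$, that is, to $L'=u\cC$.
\end{proof}

\begin{thm}\label{t:unique}
If $\sigma$ has no presentation, then $m_{\rb}(\sigma)=0$. If it has several, then $m_{\rb}(\sigma)\geq2$. If it has exactly one, then
\[
m_{\rb}(\sigma)=2^\kappa+[\text{the presentation is pinched}],\qquad\kappa=\sum_{j=0}^{f-1}\min(\delta_j,\delta_{j+f}).
\]
\end{thm}

\begin{proof}
If $\cG^\flat$ is not empty, there is a presentation. For $e\geq p$ this is Lemma \ref{l:count}, and for $e<p$ it is the existence of a torus-fixed point. If there are several presentations, $\cG$ has several points, and Corollary \ref{c:one} applies.

Suppose there is exactly one, and let $w\in W^\flat$ be the point of $\cG^\flat$. By Proposition \ref{p:chart} and Lemma \ref{l:schubert}, $W^\flat$ has multiplicity $2^\kappa$ at $w$. In the non-critical case, \eqref{e:segre} and Lemma \ref{l:point} finish the proof.

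In the critical case, put $\delta=\delta_{f-1}$ and $\delta'=\delta_{2f-1}\geq1$. In the bases \eqref{e:family}, the matrices $G_j$ with $j\neq f-1$ are the constant smooth points $\mathrm{diag}(1,u^{e-1})$. After an exchange of rows,
\[
G_{f-1}=\begin{pmatrix}u^\delta&0\\0&u^{\delta'}\end{pmatrix}+t\,\Xi,\qquad\Xi=\begin{pmatrix}0&-u^{\delta'-1}\\1&0\end{pmatrix}.
\]
We have $\det\Xi=u^{\delta'-1}$. So the tangent vector of $\cG^\flat$ lies on the tangent cone of $W^\flat$ exactly when $\delta<\delta'$. It is then a smooth point of the cone, because $\Xi_{21}$ is a unit and the quadrics can be solved for $\Xi_{12}$.

Choose generators $t,y_1,\dots,y_n$ of the maximal ideal at $w$ such that $\cG^\flat$ has ideal $I=(t^2,y_1,\dots,y_n)$. Blow up $w$, and let $E$ be the exceptional divisor. If $\delta\geq\delta'$, the $y_i$ have no common zero on $E$. Then $I$ pulls back to the ideal of $E$, and \eqref{e:segre} gives $2^\kappa$.

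If $\delta<\delta'$, the $y_i$ have one common zero $P$ on $E$, and the blow-up is smooth at $P$. Near $P$, the ideal $I$ becomes $t\cdot(t,y_1/t,\dots,y_n/t)$. So the residual scheme to $E$ is the reduced point $P$. The residual intersection formula \cite[Prop.~9.2]{Fu} gives $2^\kappa+1$.
\end{proof}

\begin{cor}\label{c:fields}
All intrinsic multiplicities of all irreducible two-dimensional representations of $G_K$ are at most $1$ if and only if $K=\Q_p$ or $K=\Q_{p^2}$.
\end{cor}

\begin{proof}
Let $e=1$ and $f\leq2$. Then $\delta=0$, and no presentation is critical. Changing one of $\eta_0,\dots,\eta_{f-1}$ changes the left side of \eqref{e:cong}. Changing all of them replaces $\chi$ by $\chi^q$. So presentations are unique, and the multiplicities are at most $1$. Theorem \ref{t:cegs}(4) covers the Steinberg weights.

For every other field we give data satisfying \eqref{e:irr} with multiplicity at least $2$.

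If $e=1$ and $f\geq3$, take $r=(1,p,1,\dots,1)$; this is one of the singular components of \cite{KS}. Then $\eta=(1,0,1,\dots,1)$ and $\eta=(0,1,1,\dots,1)$ define the same $\chi$.

If $e\geq2$ and $ef\geq3$, take $r=(1,\dots,1)$. Any $(a_0,\dots,a_{f-1})\in[0,e]^f$ with $0<a_0<e$ has two presentations. As $a_{f-1}$ can take two consecutive values, \eqref{e:irr} can be arranged.

If $e=2$ and $f=1$, take $r_0=p-1$ and the pinched presentation $(\eta_0,\delta_0)=(0,0)$.
\end{proof}

\subsection{Ramification index at most $2$}

Let $\Gamma$ be the graph of \S\ref{sss:graph}. Write $X^+$ and $X^-$ for the successor and the predecessor of a vertex $X$, when they exist.

Call a set $T$ of vertices \emph{admissible} if no arrow has both ends in $T$, and if $T$ contains the first or the second vertex of each path component. Put $\epsilon(T)=2$ if $\Gamma$ has a cycle disjoint from $T$, and $\epsilon(T)=1$ otherwise. For $X\in T$, put
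\[
\nu_T(X)=[X^-\text{ exists}]+[X^+\text{ exists and has no successor in }T].
\]

\begin{thm}\label{t:e2}
Suppose $e\leq2$. If \eqref{e:num} fails, or if the procedure of \S\ref{sss:graph} produces $1=0$, then $m_{\rb}(\sigma)=0$. Otherwise
\begin{equation}\label{e:closed}
m_{\rb}(\sigma)=\sum_T\epsilon(T)\prod_{\ell=\{X,X'\}\subset T}\big(2+2d_\ell-\nu_T(X)-\nu_T(X')\big).
\end{equation}
The sum is over the admissible sets which contain at least one coordinate of each line. The product is over the lines with both coordinates in $T$.
\end{thm}

\begin{proof}
Here $\cG=\cG^\flat\subset P=(\PP^1)^m$. Let $h_\ell$ be the class of a point on $\ell$, also written $h_X$ when $X$ is a coordinate of $\ell$. By Lemma \ref{l:degree}, $c_1(\cL)$ is numerically $\sum d_\ell h_\ell$. As $h_\ell^2=0$, Theorem \ref{t:main} reads
\[
m_{\rb}(\sigma)=\int\prod_\ell\big(1+(2+2d_\ell)h_\ell\big)\cap s(\cG,P).
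\]
Integrating line by line, we see that it suffices to prove that, after push-forward to $P$,
\begin{equation}\label{e:s}
s(\cG,P)=\sum_{T\text{ admissible}}\epsilon(T)\prod_{X\notin T}h_X\prod_{X\in T}\big(1-\nu_T(X)h_X\big).
\end{equation}

We use Aluffi's formula for monomial schemes \cite[Th.~1.1 and \S2.2]{Al}. Triangulate the complement of the Newton polyhedron in the positive orthant. Consider a simplex whose finite vertices are $0$ and the exponents of a set $A$ of arrows, and whose infinite directions are the axes indexed by a set $T$. Its contribution to the Segre class is
\begin{equation}\label{e:simplex}
\mathrm{Vol}\cdot\prod_{X\notin T}h_X\prod_{(X\to X^+)\in A}(1+h_X+h_{X^+})^{-1},
\end{equation}
where $\mathrm{Vol}$ is the normalised volume of its projection along those axes.

The region to be triangulated is a union of pyramids with apex $0$. They are indexed by the vertices of the dual polyhedron
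\[
Q=\{y\geq0\ :\ y_X+y_{X^+}\geq1\text{ for every arrow}\}.
\]
Call an arrow \emph{tight} at a point if its inequality is an equality there. To triangulate the pyramid of a vertex $y$, replace the constants $1$ by generic nearby numbers $w_a$. The simplices then correspond to the perturbed vertices $y'$ near $y$. For such a vertex, $A$ is the set of tight arrows and $T$ is the set of zero coordinates.

The polyhedron $Q$ is a product over the components of $\Gamma$, so we may treat one component. On the odd cycle there is the vertex $(\frac12,\dots,\frac12)$. It gives one simplex, of volume $2$, with $T=\emptyset$. Every other vertex $y$ has coordinates in $\{0,1\}$, and its tight arrows form paths. We choose $w$ increasing along each of these paths.

At a perturbed vertex $y'$, the tight arrows divide the component into segments, each containing exactly one element $X$ of $T$. The volume of the simplex is then $1$. Let $a$ be the arrow entering $X$, if there is one, and let $a'$ be the arrow before $a$. We make two observations.
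\begin{itemize}
\item The arrows $a$ and $a'$ are not both tight. Otherwise $y'_{X^{--}}=w_{a'}-w_a<0$.
\item The arrow $a$ is tight. Otherwise $y'_{X^-}>w_a$, so $X^-\notin T$ and $a'$ is tight. But $a$ is tight at $y$, so $y'_{X^-}\leq w_{a'}<w_a$, a contradiction.
\end{itemize}
Hence $T$ is admissible and not empty, and the arrows which are not tight are exactly the arrows $X^{--}\to X^-$ with $X\in T$.

Conversely, start from a non-empty admissible $T$, and solve the equations given by this rule. For $w=1$ they define a vertex $y$ of $Q$. For the $w$ attached to $y$, the coordinates outside $T$ are positive, because $w$ increases. The omitted inequalities are strict: either they are already strict at $y$, or $y'_{X^-}=w_a>w_{a'}$. So each admissible $T$ occurs exactly once.

The number of tight arrows at $X\in T$ is $\nu_T(X)$. As $h_X^2=0$, the sum of the terms \eqref{e:simplex} is \eqref{e:s}.
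\end{proof}

\begin{ex}
Let $e=2$, let $f$ be odd and let $r_j=p-1$ for all $j$. Take $c_i=0$ for $i$ even and $c_i=1$ for $i$ odd. There are $f$ lines, each with $d_\ell=1$. The even coordinates form a cycle and the odd ones are isolated. For $f=1,3,5$ the multiplicities are $2$, $8$ and $42$.
\end{ex}

\subsection{Vanishing sums of roots of unity}

\begin{thm}\label{t:sums}
Let $f=1$, $r_0=2$, $k\geq2$ and $3k+1\leq e\leq p-1$. Suppose that $(c_0,c_1)=(k,e+1-k)$. Then $m_{\rb}(\sigma)=3\cdot2^{k-1}-(2^k-z_k(p))/k$.
\end{thm}

\begin{proof}
Put $n=e+1$, so that $n-3k\geq2$.

\emph{First step: a divisor on a Schubert variety.} Consider the stack of pairs $(D,L)$ with $\Phi L\subset L$ and $\det\Phi L=u^n\det L$. As in Proposition \ref{p:chart}, it is smooth-locally isomorphic to $\widetilde S_n$, through the matrix $G$ of $\varphi$. The argument for \eqref{e:bound} and \eqref{e:n} shows that its fibre over $D(\rb)$ is the reduced point $L=\cC$. So the image of $\cY$ in this stack maps isomorphically onto $\cZ(\sigma)$ near $D(\rb)$.

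This image is the locus where $G$ kills a non-zero constant vector modulo $u^2$. The condition is invariant under left multiplication, so it defines a reduced subscheme $X\subset S_n$. We must find the multiplicity of $X$ at $\mathrm{diag}(u^k,u^{n-k})$.

Near this point, each lattice is the row span of a unique matrix $\left(\begin{smallmatrix}A&B\\C&*\end{smallmatrix}\right)$ of determinant $u^n$, where $A$ is monic of degree $k$, $\deg B<n-k$ and $\deg C<k$. So a neighbourhood of the point in $S_n$ is
\[
S=\{(A,B,C)\ :\ BC+u^n\equiv0\pmod A\},
\]
with the coefficients $A_l,B_l,C_l$ as coordinates. By Lemma \ref{l:schubert}, it is normal and Cohen--Macaulay, of dimension $n$ and of multiplicity $2^k$ at the origin.

The equation involves only $B$ and $C$ modulo $A$. Dividing it by $u$, we see that the subscheme $Y=\{A_0=B_0=0\}$ is, up to smooth factors, the analogue of $S$ for $(n-1,k-1)$. It is thus a reduced divisor of multiplicity $2^{k-1}$.

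Where $G(0)\neq0$, we can write locally $G\equiv\binom{\alpha_1}{\alpha_2}(\beta_1\ \beta_2)\pmod{u^2}$, with both factors unimodular. On this locus, $\widetilde S_n$ is smooth over the variety of rank one matrices modulo $u^2$. Hence $X$ is the smooth divisor $(\beta_1\beta_2'-\beta_1'\beta_2)(0)=0$, and $Y$ is the divisor $\alpha_1(0)=0$. Now
\[
g:=A_0B_1-A_1B_0=\alpha_1(0)^2\,(\beta_1\beta'_2-\beta'_1\beta_2)(0).
\]
The complement of this locus has codimension $2$, so $\operatorname{div}(g)=X+2Y$. Therefore
\begin{equation}\label{e:div}
m_{\rb}(\sigma)=\mult(\operatorname{div}g)-2^k.
\end{equation}

Let $\Pi$ be a generic linear subspace of dimension $k+1$ in the space of coefficients. The germ $\Sigma=S\cap\Pi$ is a Cohen--Macaulay curve of multiplicity $2^k$, and $\mult(\operatorname{div}g)$ is the length of $\cO_\Sigma/g$.

\emph{Second step: the branches of $\Sigma$.} We construct $2^k$ points of $\Sigma$ over $\F[[t]]$ with $A_0=-t^k$. Fix $0\leq i\leq k$. The functions $A_0$, $B_l$ $(l<i)$ and $C_l$ $(l<k-i)$ are coordinates on $\Pi$. Introduce $k$ unknowns by setting
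\[
B_l=t^{k+i-l}y_l\quad(l<i),\qquad C_l=t^{2k-i-l}y'_l\quad(l<k-i).
\]
The other coefficients $A_l,B_l,C_l$ are then congruent modulo $t^{k+1}$ to $\bar a_lt^k,\bar b_lt^k,\bar c_lt^k$, where the constants $\bar a_l,\bar b_l,\bar c_l$ are generic. Put $\bar c_k=0$, and
\[
\tilde A(z)=t^{-k}A(tz),\qquad\tilde B(z)=t^{-k-i}B(tz),\qquad\tilde C(z)=t^{-2k+i}C(tz).
\]
These polynomials have integral coefficients, and $\tilde A\equiv z^k-1+\bar a_1tz\pmod{t^2}$. The equation of $S$ becomes
\begin{equation}\label{e:hensel}
\tilde B\tilde C+t^{n-3k}z^n\equiv0\pmod{\tilde A}.
\end{equation}

Since $k<p$, the polynomial $z^k-1$ is separable. For each subset $I\subset\mu_k$ with $k-i$ elements, \eqref{e:hensel} has the solution modulo $t$
\[
\tilde B\equiv\bar b_i\prod_{\zeta\notin I}(z-\zeta),\qquad\tilde C\equiv\bar c_{k-i}\prod_{\zeta\in I}(z-\zeta).
\]
A first order deformation of this solution changes $\tilde C$ by a polynomial of degree $<k-i$ which vanishes on $I$. It changes $\tilde B$ by a polynomial of degree $<i$ which vanishes on $\mu_k\smallsetminus I$. Both are zero, so the solution lifts by Hensel's lemma. The $2^k$ points obtained are distinct, because $\ord_tB_0=k+i$.

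At each of these points, $A_0$ has the least valuation among the coordinates. So a branch of $\Sigma$ through one of them has multiplicity equal to its degree over the $A_0$-line, and it carries at most that many of the points. As $\mult\Sigma=2^k$, these branches exhaust $\Sigma$, they are reduced, and each carries exactly that many points. Consequently
\begin{equation}\label{e:length}
\mult(\operatorname{div}g)=\frac1k\sum_{I\subset\mu_k}\ord_tg.
\end{equation}

\emph{Third step: the order of $g$.} Let $z_\zeta\equiv\zeta$ be the roots of $\tilde A$. Modulo $t^2$ they depend only on $\bar a_1$. For $\zeta\notin I$, the element $\tilde C(z_\zeta)$ is a unit, so $\tilde B(z_\zeta)\equiv0\pmod{t^2}$ by \eqref{e:hensel}. Hence
\[
\tilde B\equiv(b+t\bar b_{i+1}z)\prod_{\zeta\notin I}(z-z_\zeta)\pmod{t^2},\qquad\text{with }b\equiv\bar b_i\pmod t.
\]
Up to a unit, $g$ is $t^{2k+i-1}$ times
\[
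\Big(\frac{\tilde B'}{\tilde B}-\frac{\tilde A'}{\tilde A}\Big)(0)\equiv\sum_{\zeta\in I}z_\zeta^{-1}+t\,\frac{\bar b_{i+1}}{\bar b_i}\pmod{t^2}.
\]
This is a unit if $\sum_{\zeta\in I}\zeta^{-1}\neq0$. Otherwise it has order exactly $1$, because $\bar b_{i+1}$ is generic. So
\[
\ord_tg=2k+i-\Big[\sum_{\zeta\in I}\zeta^{-1}\neq0\Big].
\]
The mean value of $i$ over all subsets $I$ is $k/2$. Thus \eqref{e:length} equals $5\cdot2^{k-1}-(2^k-z_k(p))/k$, and \eqref{e:div} gives the theorem.
\end{proof}

\begin{ex}
Take $k=16$ and $e=49$. For every $p>49$, we have $\cG^\flat=\PP^1$, and the presentations are $(\eta_0,\delta_0)=(1,14)$ and $(0,16)$.

In characteristic $0$, a subset of $\mu_{16}$ has sum zero only if it is stable under $\zeta\mapsto-\zeta$. So for all large $p$ we have $z_{16}(p)=2^8$ and $m_{\rb}(\sigma)=94224$. In $\F_{97}$ we have
\[
\mu_{16}=\{\pm1,\pm8,\pm12,\pm18,\pm22,\pm27,\pm33,\pm47\}\qquad\text{and}\qquad 1+8+18-27=0.
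\]
Hence $m_{\rb}(\sigma)>94224$ for $p=97$.
\end{ex}

\end{document}
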